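\documentclass[11pt,reqno]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amssymb,amsmath,amsthm,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\renewcommand{\P}{\mathbb{P}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\JJ}{\mathcal{J}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\YY}{\mathcal{Y}}
\DeclareMathOperator{\gon}{gon}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\rank}{rank}

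\title{Curves of Least Gonality on Very General Hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the least gonality of a curve on a very general complex hypersurface $X\subseteq\P^{n+1}$ of degree $d$. It equals $d-\lfloor(\sqrt{24n-7}-1)/2\rfloor$ whenever $d\ge 4n$. For large $n$ the same formula holds in the whole range $d\ge 2n$ in which $X$ contains no line. The lower bound known before was $d-2n+1$.

More generally, we compute the least covering gonality of a subvariety of any given dimension, and we show that the curves of gonality at most $d-\sqrt{4n+2}$ are plane sections. The proofs relate pencils of low degree to lines and planes having higher-order contact with $X$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection*{Motivation and Background}
The \emph{gonality} $\gon(C)$ of an irreducible projective curve is the least degree of a nonconstant map from its normalization to $\P^1$. Let $X\subseteq\P^{n+1}$ be a very general hypersurface of degree $d$. If $d\le 2n-1$, then $X$ contains a line. If $d\ge 2n$ and $n\ge 3$, then $X$ contains no rational curve, by the work of Clemens, Ein and Voisin \cite{Cle,Ein,Voi}. It is natural to ask how far from rational the curves on $X$ must then be, that is, to ask for the least gonality of a curve on $X$. Equivalently, one asks for the first symmetric power of $X$ that contains a rational curve. The question belongs to the study of measures of irrationality; see \cite{BDELU,CCZ} and the survey \cite{CM}.

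\subsection*{Geometric Setup and State of the Art}
For $1\le k\le n$, let $\gon_k(X)$ be the least integer $c$ for which there is an irreducible subvariety $Z\subseteq X$ of dimension $k$ whose general point lies on a curve $C\subseteq Z$ with $\gon(C)\le c$. Thus $\gon_1(X)$ is the least gonality of any curve on $X$, and $\gon_n(X)$ is the \emph{covering gonality} of $X$. Bastianelli, De Poi, Ein, Lazarsfeld and Ullery \cite[Proposition 3.8]{BDELU} proved that
\begin{equation}\label{eq: BDELU}
\gon_k(X)\ge d-2n+k\qquad\text{for $d\ge 2n$.}
\end{equation}

Much more is known for $k=n$. Lopez and Pirola \cite{LP} settled the case of surfaces. For $d\ge 2n+2$, Bastianelli, Ciliberto, Flamini and Supino \cite{BCFS} showed that $\gon_n(X)=d-\lfloor(\sqrt{16n+1}-1)/2\rfloor$, except in two infinite series of dimensions where the value might be smaller by one. They show that the curves of a covering family of low gonality lie on cones of lines having high contact with $X$, and we follow this strategy. A curve that does not move in a covering family inherits far fewer canonical forms from $X$. To our knowledge, \eqref{eq: BDELU} has remained the best lower bound for such curves. For $k=1$ and $d=2n$ it is vacuous.

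A parameter count suggests the answer. Pairs $(x,\Pi)$ of a point and a plane through it depend on $3n-1$ parameters. Asking that $X\cap\Pi$ have multiplicity at least $h$ at $x$ imposes $\binom{h+1}{2}$ conditions, and then projection from $x$ has degree at most $d-h$. These curves should sweep out a locus of dimension $3n-\binom{h+1}{2}$, as long as this number is at most $n$. We therefore set
\[
h(n,k)\coloneqq\max\left\{h\ \middle|\ \tbinom{h+1}{2}\le 3n-k\right\}=\left\lfloor\frac{\sqrt{24n-8k+1}-1}{2}\right\rfloor.
\]

\subsection*{Main Results}
Our results hold for $n\ge 2$ under the assumption
\begin{equation}\label{eq: range}
d\ge 4n,\qquad\text{or}\qquad d\ge 2n\ \text{ and }\ n\ge n_0,
\end{equation}
where $n_0$ is an absolute constant, fixed in Section \ref{proof3}. The first theorem confirms the parameter count. Its proof is given in Section \ref{proof1}.

\begin{theorem}\label{thm: main}
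Let $X\subseteq\P^{n+1}$ be a very general hypersurface of degree $d$ satisfying \eqref{eq: range}. Then $\gon_k(X)=d-h(n,k)$ for all $1\le k\le n$. In particular, the least gonality of a curve on $X$ is
\[
\gon_1(X)=d-\left\lfloor\frac{\sqrt{24n-7}-1}{2}\right\rfloor.
\]
\end{theorem}

For $n\ge n_0$ this determines $\gon_1(X)$ in every degree. It jumps from $1$ at $d=2n-1$ to about $2n-\sqrt{6n}$ at $d=2n$. We have not computed $n_0$, and we do not treat the finitely many pairs with $n<n_0$ and $2n\le d<4n$. For $k=n$, the formula is the one conjectured in \cite{BCFS} for all dimensions.

In Section \ref{proof2} we classify the curves of low gonality.

\begin{theorem}\label{thm: plane}
Let $X$ be as in Theorem \ref{thm: main}, and let $h$ be a positive integer with $h^2\ge 4n+2$. The curves on $X$ of gonality at most $d-h$ are exactly the plane sections having a point of multiplicity at least $h$. Their union is closed. It has dimension $3n-\binom{h+1}{2}$ if this number is positive, and is empty otherwise. In particular, for $n\ge 13$ every curve of least gonality on $X$ is a plane section.
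\end{theorem}

The lower bounds rest on the following description of all pencils of degree less than $d$, proved in Section \ref{proof3}. For covering families and $d\ge 2n+2$, a statement of this kind is in \cite{BCFS}.

\begin{theorem}\label{thm: cone}
Let $X$ be as in Theorem \ref{thm: main}, let $C\subseteq X$ be an irreducible curve, and let $\pi\colon\widetilde C\to\P^1$ be a map of degree $c<d$ from its normalization. There is a point $x\in X$ such that the general fiber $\Gamma_u$ of $\pi$ lies on a line $\ell_u$ with $\ell_u\cdot X=\Gamma_u+(d-c)x$.
\end{theorem}

In Section \ref{sec: swept} we adapt the Grassmannian technique of Riedl and Yang \cite{RY1,RY2}, as refined by Coskun and Riedl \cite{CR}. It supplies canonical forms on every curve of low gonality, and it controls the rational curves in the cones of higher-order tangent lines. When $d$ is close to $2n$, these forms only show that the fibers of a pencil lie on curves of degree at most four. The main new step, in Section \ref{sec: pencils}, reduces this degree to one. In Section \ref{sec: planes} we construct the extremal curves from the top Chern class of a jet bundle, and Section \ref{sec: cones} completes the proofs.

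\subsection*{Illustrative Example}
Let $n=8$ and $d\ge 32$. The covering gonality of $X$ is $d-5$, while \eqref{eq: BDELU} gives $\gon_1(X)\ge d-15$. Pointed planes in $\P^9$ depend on $23$ parameters, and points of multiplicity $6$ and $7$ impose $21$ and $28$ conditions. Theorems \ref{thm: main} and \ref{thm: plane} say that $\gon_1(X)=d-6$. The curves attaining this value are the plane sections with a sextuple point, and they sweep out a closed subset of dimension $3$.

To see why there are no others, consider the $11$-dimensional family of pairs $(x,\ell)$ with $\ell\cdot X\ge 6x$. For fixed $x$, these lines form an intersection of type $(1,2,3,4,5)$ in $\P^8$. By Theorem \ref{thm: cone}, a curve of gonality at most $d-6$ produces a rational curve in such an intersection. For $[\ell]$, lying on a line in this intersection imposes $8$ conditions, which leaves $3$ parameters. By Proposition \ref{prop: rational}, lying on any other rational curve imposes at least $13$ conditions, which is too many.

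\section{Cayley--Bacharach conditions}\label{sec: CB}

{\bf Notation.} We work over $\C$. We write $S_a$ for the space of forms of degree $a$ on the projective space under consideration, $H$ for the hyperplane class, and $\widetilde C$ for the normalization of a curve $C$. A very general hypersurface of degree $d\ge 2n$ in $\P^{n+1}$ is smooth and contains no line. If a curve $C$ dominates a curve $C'$, then $\gon(C')\le\gon(C)$, as one sees by taking norms.

The curves, pencils and surfaces that we attach to an equation $F\in S_d$ vary in countably many algebraic families. By Noetherian induction, an assertion about all such objects on a very general hypersurface follows once it is proved for the general member of each irreducible family dominating $S_d$. We shrink the base of a family, or replace it by an \'etale cover, without comment.

\begin{definition}
An irreducible curve $C\subseteq\P^N$ is \emph{$a$-positive} if $H^0(\widetilde C,K_{\widetilde C}-aH)\ne 0$. A finite set $\Gamma\subseteq\P^N$ \emph{satisfies $\mathrm{CB}(a)$} if every form of degree $a$ vanishing at all points of $\Gamma$ but one also vanishes at the remaining point.
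\end{definition}

We use the following known results. Part (1) is \cite[Lemma 2.4]{BCD}. Part (2) is the case $h=5$ of the main theorem of Picoco \cite{Pic}.

\begin{theorem}\label{thm: CB}
Let $\Gamma\subseteq\P^N$ be a set of $c\ge 1$ distinct points satisfying $\mathrm{CB}(a)$, with $a\ge 1$.
\begin{enumerate}
\item If $c\le 2a+1$, then $\Gamma$ lies on a line.
\item If $c\le 5a-11$, then $\Gamma$ lies on a possibly reducible curve of degree at most $4$.
\end{enumerate}
\end{theorem}

The next two lemmas are standard; compare \cite{LP,BDELU}.

\begin{lemma}\label{lem: trace}
Let $C$ be $a$-positive with $a\ge 0$. The general fiber of any nonconstant map $\widetilde C\to\P^1$ satisfies $\mathrm{CB}(a)$, and $\gon(C)\ge a+2$.
\end{lemma}
\begin{proof}
Let $\omega\ne 0$ be a section of $K_{\widetilde C}-aH$. For $G\in S_a$, the trace of $G\omega$ is a holomorphic form on $\P^1$, hence zero. On a general fiber $\Gamma$ this reads $\sum_{q\in\Gamma}w_qG(q)=0$, with nonzero weights $w_q$ independent of $G$. So $\Gamma$ satisfies $\mathrm{CB}(a)$. Since at most $a+1$ points impose independent conditions on $S_a$, we get $|\Gamma|\ge a+2$.
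\end{proof}

\begin{lemma}\label{lem: covering}
Let $W$ be a smooth variety and $L$ a line bundle with $H^0(W,K_W-L)\ne 0$. Let $\CC\to T$ be a smooth family of projective curves over an irreducible base, with a dominant morphism $\CC\to W$ that is nonconstant on the fibers. Then $H^0(\CC_t,K_{\CC_t}-L)\ne 0$ for general $t$.
\end{lemma}
\begin{proof}
Choose a general point of $\CC$, lying over $t$. There is a smooth subvariety $T'\ni t$ of dimension $\dim W-1$ such that $\CC'=\CC\times_TT'\to W$ is \'etale at this point. Pull back a nonzero section of $K_W-L$ to $\CC'$ and use $K_{\CC'}|_{\CC_t}=K_{\CC_t}$.
\end{proof}

\section{Loci swept out by curves}\label{sec: swept}

Fix positive integers $d_1,\dots,d_s$. On $\P^m$ we set
\[
E=\bigoplus_{i=1}^sS_{d_i},\qquad E'=\bigoplus_{i=1}^sS_{d_i-1},\qquad \UU_m=\{(p,f)\in\P^m\times E\mid f(p)=0\}.
\]
The variety $\UU_m$ is a vector bundle over $\P^m$. Its canonical class is $\kappa(m)H$, where $\kappa(m)=\sum_id_i-m-1$.

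Consider a family of irreducible curves $C_t\subseteq\P^N$ over an irreducible base. After shrinking the base, their normalizations form a smooth family and their Hilbert function is constant. For $m\ge N$, let $\YY_m\subseteq\UU_m$ be the closure of the set of pairs $(p,f)$ such that $p\in\iota(C_t)\subseteq V(f)$ for some $t$ and some linear embedding $\iota\colon\P^N\to\P^m$. It is irreducible and $\mathrm{GL}_{m+1}$-invariant. We denote its codimension by $j(m)$.

Fix $p=[1:0:\cdots:0]$. Let $A\subseteq E$ and $B\subseteq A$ be the fibers of $\UU_m$ and $\YY_m$ over $p$. The stabilizer of $p$ is connected, so $B$ is irreducible, of codimension $j(m)$ in $A$. Let $M$ be the space of linear forms vanishing at $p$, so that $M\cdot E'=A$. For general $f\in B$ and any $g\in E'$, consider
\[
\mu_g\colon M\longrightarrow A/T_fB,\qquad \lambda\longmapsto[\lambda g].
\]
The images of these maps span $A/T_fB$. We define $\gamma(m)$ as the maximal rank of $\mu_g$. In particular, $\gamma(m)\ge 1$ whenever $j(m)\ge 1$.

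\begin{lemma}\label{lem: tower}
We have $j(m+1)\le j(m)-\gamma(m)$. If $j(m)=0$, then the general $C_t$ is $\kappa(m)$-positive.
\end{lemma}
\begin{proof}
Let $f\in B$ be general, so that $f$ vanishes on a curve $\iota(C_t)$ through $p$. Let $\tilde g$ be any tuple of forms of degrees $d_i-1$ on $\P^{m+1}$, and let $\lambda\in M$. Then $f+(x_{m+1}+\lambda)\tilde g$ vanishes on a copy of $C_t$ through $p$, lying in the hyperplane $x_{m+1}=-\lambda$. At $\lambda=0$, the image of the differential of this parametrization is spanned by $T_fB$, all multiples of $x_{m+1}$, and $Mg$, where $g=\tilde g|_{x_{m+1}=0}$. It has codimension $j(m)-\rank\mu_g$. This proves the first claim. The second follows from Lemma \ref{lem: covering} with $W=\UU_m$.
\end{proof}

When the codimension drops only by one, a distinguished line passes through the general point. This phenomenon and the bracket computation below are due to Voisin \cite{Voi}; see also \cite{Pac,CRan,CR}. Let $w(r)$ be the sum of the $r$ smallest entries of the list
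\[
0,1,\dots,d_1,\quad 0,1,\dots,d_2,\quad\dots,\quad 0,1,\dots,d_s.
\]
Let $\G$ be the Grassmannian of lines in $\P^m$, with tautological bundle $U$ and Pl\"ucker class $\sigma$.

\begin{proposition}\label{prop: lines}
Assume that the $C_t$ are not lines, that $j=j(m)\ge 2$, and that $\gamma(m)=1$. Put $r=j+m+s-2$. Then $r\le\sum_i(d_i+1)$, and for general $t$ the curve $\widetilde C_t$ dominates a curve in $\G$ that is $(w(r)-m-1)$-positive in the Pl\"ucker embedding.
\end{proposition}
\begin{proof}
Let $f\in B$ be general. All maps $\mu_g$ have rank at most one. If $\mu_g$ and $\mu_{g'}$ have independent images, then they have the same kernel, since otherwise their sum has rank two. As the images span a space of dimension $j\ge 2$, all nonzero $\mu_g$ have the same kernel. It consists of the linear forms vanishing on a line $\ell(f)\ni p$. Hence $T_fB$ contains the space $I_{\ell(f)}\subseteq E$ of tuples vanishing on $\ell(f)$.

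We claim that the differential of $f\mapsto\ell(f)$ vanishes on $I_{\ell(f)}$. Near a general point $f_0$, choose coordinates so that $\ell(f)$ has equations $x_i=a_i(f)x_1$ for $2\le i\le m$, with $a_i(f_0)=0$. The vector fields $f\mapsto(x_i-a_i(f)x_1)g$ are tangent to $B$, and so are their brackets. At $f_0$ this gives
\[
da_l(x_ig)\,[x_1g']=da_i(x_lg')\,[x_1g]\quad\text{in $A/T_{f_0}B$,}
\]
for all $2\le i,l\le m$ and $g,g'\in E'$. The classes $[x_1g]$ span $A/T_{f_0}B$. If $[x_1g]\ne 0$, we may choose $g'$ with $[x_1g']$ independent of it, and we get $da_l(x_ig)=0$. Such $g$ span $E'$, which proves the claim.

By equivariance we obtain a rational map $\YY_m\dashrightarrow\G\times E$, $(p,f)\mapsto(\ell,f)$. Let $\overline\YY$ be the closure of its image. Its codimension $\rho$ satisfies
\[
\rho\ge(2m-2+\dim E)-(m+\dim E-s-j)=r.
\]
By the claim, the tangent space of $\overline\YY$ at a general point $(\ell,f)$ contains $0\oplus I_\ell$. By invariance, it surjects onto $T_\ell\G$. So the normal space is a quotient of $E/I_\ell$, which is the fiber of $\mathcal S=\bigoplus_i\Sym^{d_i}U^\vee$. In particular $r\le\rho\le\rank\mathcal S$.

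Let $W\to\overline\YY$ be a resolution. Contracting top forms on $\G\times E$ with vectors of $E$ gives a map $\bigwedge^\rho E\otimes K_{\G\times E}\to K_W$ on $W$. It vanishes generically, hence everywhere, on wedges with a factor in $I_\ell$. It therefore induces a generically surjective map
\[
\textstyle\bigwedge^\rho\mathcal S\otimes\OO(-(m+1)\sigma)\longrightarrow K_W.
\]
Both coordinates of every weight of the $\mathrm{GL}_2$-module defining $\bigwedge^\rho\mathcal S$ are at least $w(\rho)\ge w(r)$. So $\bigwedge^\rho\mathcal S$ is a sum of bundles $\Sym^aU^\vee\otimes\OO(b\sigma)$ with $b\ge w(r)$, and its twist by $-w(r)\sigma$ is globally generated. Consequently $K_W-(w(r)-m-1)\sigma$ has a nonzero section.

Along a general curve $\iota(C_t)\times\{f\}\subseteq\YY_m$ the line $\ell$ is not constant, because it passes through the moving point and $C_t$ is not a line. The images of these curves cover $\overline\YY$, and their normalizations lift to $W$. We conclude by Lemma \ref{lem: covering}.
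\end{proof}

\subsection{Curves on hypersurfaces}
Part (1) below goes back to Ein and Voisin \cite{Ein,Voi}.

\begin{proposition}\label{prop: positive}
Let $X\subseteq\P^{n+1}$ be very general of degree $d\ge 2n$, and let $C\subseteq X$ be an irreducible curve.
\begin{enumerate}
\item The curve $C$ is $(d-2n-1)$-positive.
\item If $n\ge 7$ and $\gon(C)\le 4n$, then $C$ is $(d-n-\lfloor n/2\rfloor-2)$-positive.
\end{enumerate}
\end{proposition}
\begin{proof}
We may assume that $C$ is the general member of a family dominating $S_d$. Apply the construction above with $s=1$, $d_1=d$ and $N=n+1$. The map $\YY_{n+1}\to S_d$ is dominant with fibers of positive dimension, so $j(n+1)\le n-1$. By Lemma \ref{lem: tower}, $j(m)=0$ for some $m\le 2n$, and (1) follows.

In case (2), suppose that $j(m)\ge 2$ and $\gamma(m)=1$ for some $m\ge n+1$. In Proposition \ref{prop: lines} we have $r\ge m+1$, so $w(r)\ge\binom{m+1}{2}$. Lemma \ref{lem: trace} gives
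\[
\gon(C)\ge\binom{m+1}{2}-m+1\ge\frac{(n+2)(n-1)}{2}+2>4n,
\]
a contradiction. So $j(m)$ drops by at least two at each step for as long as it is at least two. Hence $j(m)=0$ for some $m\le n+1+\lfloor n/2\rfloor$, and (2) follows.
\end{proof}

\subsection{Rational curves on complete intersections}
For hypersurfaces, bounds of the following kind are in \cite{RY1,CR}. Related results on very general complete intersections were obtained by Bastianelli and Pacienza \cite{BP}. We need a codimension estimate that also covers special equations.

\begin{proposition}\label{prop: rational}
Assume that $\sum_i(d_i-1)\ge 3$ and $\kappa(m)\ge 0$. The tuples $f\in A$ such that $V(f)$ contains a rational curve through $p$ that is not a line lie in a countable union of subvarieties of codimension at least $2\kappa(m)+1$ in $A$.
\end{proposition}
\begin{proof}
These curves form countably many families as above. For each of them we prove $j(m)\ge 2\kappa+1$ by induction on $\kappa=\kappa(m)$. A rational curve is not $0$-positive, so Lemma \ref{lem: tower} gives $j(m)\ge 1$. This settles the case $\kappa=0$.

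Let $\kappa\ge 1$. By induction $j(m+1)\ge 2\kappa-1$, so $j=j(m)\ge 2\kappa$, and we are done if $\gamma(m)\ge 2$. Suppose that $\gamma(m)=1$. The list defining $w$ has $s$ zeros and $s$ ones. For $r=j+m+s-2$ this gives
\[
w(r)\ge(r-s)+\max\{0,r-2s\}=j+m-2+\max\{0,j+m-2-s\}.
\]
If $j\ge 3$, then $w(r)\ge m+1$. If $j=2$, then $\kappa=1$ and $m=\sum_id_i-2\ge s+1$, so again $w(r)\ge m+1$. Proposition \ref{prop: lines} now produces a $0$-positive rational curve, which is impossible.
\end{proof}

\section{Pencils with fibers on curves of low degree}\label{sec: pencils}

If the fibers of a pencil lie on curves of low degree, these curves sweep out a surface on which the equation of $X$ factors. We show that such a factorization must be very unbalanced. The surface may have arbitrarily large degree, so we cannot simply count the conditions it imposes. Instead we compare degrees of vector bundles on the base of the pencil, in the spirit of the genus bounds of \cite{Cle,Ein}.

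\begin{proposition}\label{prop: splitting}
There is an absolute constant $\theta$ with the following property. Let $X\subseteq\P^{n+1}$ be very general of degree $d\ge n\ge 2$. Let $\Sigma_0\subseteq\P^1\times\P^{n+1}$ be an irreducible surface, not contained in $\P^1\times X$, whose image in $\P^{n+1}$ is a surface and whose general fiber $D_u$ over $\P^1$ is a curve of degree $\delta\le 4$. Let $Z_1\not\subseteq\Sing\Sigma_0$ be a component of $\Sigma_0\cap(\P^1\times X)$, of degree $c\ge 1$ over $\P^1$. Then
\[
\min\{c/\delta,\ d-c/\delta\}^2\le\theta d.
\]
\end{proposition}
\begin{proof}
All constants implied by $O(\cdot)$ are absolute, and we may assume that $d$ exceeds any absolute constant. Let $\xi$ be the class of a fiber over $\P^1$, and put $e=H^2\cdot\Sigma_0\ge 1$. The general $D_u$ is reduced, and none of its components lies in $X$.

Let $Z_1,\dots,Z_l$ be the components of $\Sigma_0\cap(\P^1\times X)$ that dominate $\P^1$. Let $g_i$ be their geometric genera, and put $c_i=Z_i\cdot\xi$. Then
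\begin{equation}\label{eq: sums}
\sum_ic_i\le\delta d,\qquad\sum_iZ_i\cdot H\le de.
\end{equation}
We write $\sum'$ for sums over the indices with $Z_i\not\subseteq\Sing\Sigma_0$.

A general linear projection to $\P^2$ induces a finite birational map from $\Sigma_0$ onto a hypersurface $\Sigma_1\subseteq\P^1\times\P^2$ of bidegree $(e,\delta)$. It is an isomorphism at the generic point of each $Z_i\not\subseteq\Sing\Sigma_0$. Let $\Sigma$ be the minimal resolution of the common normalization of $\Sigma_0$ and $\Sigma_1$.

\smallskip\noindent\emph{Step 1: forms on the fibers.}
Let $\VV_a$ and $\II_a$ be the image and the kernel of the restriction map $S_a\otimes\OO_{\P^1}\to(\mathrm{pr}_1)_*\OO_{\Sigma_0}(aH)$. Both are vector bundles on $\P^1$, and the general fiber of $\II_a$ is $I(D_u)_a$.

The forms in the three variables of the projection generate a subsheaf of $\VV_d$. It is the cokernel of multiplication by the equation of $\Sigma_1$, so it has degree $e\binom{d-\delta+2}{2}$. The quotient of $\VV_d$ by this subsheaf is globally generated. Hence
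\begin{equation}\label{eq: degree V}
\deg\VV_d\ge\tfrac12d^2e-O(de).
\end{equation}
If $\OO(b)\subseteq\VV_a$, then $aH-b\xi$ is effective on $\Sigma$, and intersecting with $H$ gives $b\le ae$. Thus
\begin{equation}\label{eq: sub}
\text{a subsheaf of $\VV_a$ of rank $r$ has degree at most $rae$.}
\end{equation}

Reduced curves of degree at most $4$ span at most a $\P^7$, and in $\P^7$ they form a bounded family. So their ideals are generated in degrees at most some absolute constant $a_0$, and $\rank\VV_{a_0}=O(1)$. By \eqref{eq: sub}, $\deg\II_{a_0}\ge-O(e)$. All summands of $\II_{a_0}$ have nonpositive degree, so each has degree at least $-O(e)$. The map $\II_{a_0}\otimes S_{d-a_0}\to\II_d$ is generically surjective. Therefore
\begin{equation}\label{eq: quot}
\text{a torsion-free quotient of $\II_d$ of rank $r$ has degree at least $-O(re)$.}
\end{equation}

\smallskip\noindent\emph{Step 2: deformations.}
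We may assume that our data form the general member $b$ of a family over a base $T$ that is \'etale over $S_d$, with equations $F_b$, and that the normalizations $\widetilde Z_i$ vary in smooth families. We identify $T_bT$ with $S_d$. We construct subsheaves
\[
\KK_3\subseteq\KK_2\subseteq\KK_1\subseteq S_d\otimes\OO_{\P^1}
\]
by fixing, in turn, the curve $D_u$, the points of $X\cap D_u$, and the restriction of the equation to $D_u$.

The Chow form $\Phi_b(u)$ of $D_{b,u}$ takes values in a fixed vector space $\mathsf V$ and has degree $e$ in $u$. Differentiating in $b$ gives a map $S_d\otimes\OO\to\mathsf V\otimes\OO(e)$. Let $\KK_1$ be its kernel. Curves of degree at most $4$ in $\P^{n+1}$ depend on $O(n)$ parameters. So this map has rank $O(n)$, and its image has degree at most $O(ne)$. At a general point $(b,u)$, a vector of $\KK_1$ is tangent to a level set of $(b,u)\mapsto\Phi_b(u)$, by generic smoothness. On this level set the curve $D_{b,u}$ is constant.

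Let $N_i$ be the normal sheaf of $\widetilde Z_i\to\P^1\times\P^{n+1}$ modulo torsion, and let $\pi_i\colon\widetilde Z_i\to\P^1$ be the projection. The deformation of $Z_i$ gives a map $\beta_i\colon S_d\otimes\OO\to\pi_{i*}N_i$. For general $u$, it records the velocities in $\P^{n+1}$ of the points of $Z_i$ over $u$.
\begin{itemize}
\item If $Z_i\subseteq\Sing\Sigma_0$, these points are singular on $D_u$. They do not move when $D_u$ is fixed, so $\beta_i(\KK_1)=0$.
\item Otherwise they are smooth points of $D_u$, and they move along $D_u$ when it is fixed. So $\beta_i(\KK_1)\subseteq\pi_{i*}L_i$, where $L_i\subseteq N_i$ is the line subbundle generically determined by the tangent plane of $\Sigma_0$.
\end{itemize}
In the second case, the tangent planes of $\Sigma_0$ extend to a rank two subbundle of the pullback of $T(\P^1\times\P^{n+1})$ to $\widetilde Z_i$. This is an extension of a subsheaf of $\pi_i^*T\P^1$ by a line subbundle of the pullback of $T\P^{n+1}$. Since $\Omega_{\P^{n+1}}(2)$ is globally generated, its degree is at most $2c_i+2Z_i\cdot H$. It follows that
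\[
\deg L_i\le 2g_i-2+2(c_i+Z_i\cdot H),\qquad h^0(L_i)\le g_i+2(c_i+Z_i\cdot H).
\]
Let $\KK_2\subseteq\KK_1$ be the common kernel of the $\beta_i$. The degree of a bundle on $\P^1$ is at most the dimension of its space of sections. By \eqref{eq: sums}, the quotient $\KK_1/\KK_2$ has rank $O(d)$ and degree at most $\sum'g_i+O(de)$.

At a general point $(b,u)$, a vector $v\in\KK_2$ is tangent to a submanifold on which both $D_{b,u}$ and the points of $X_b\cap D_{b,u}$ are constant. Along it, the divisor of $F_b$ on the normalization of $D_u$ is constant. So $v$ restricts to a scalar multiple of $F_b$ on each component of $D_u$. The image of $\KK_2$ in $\VV_d$ therefore has rank at most $4$, and degree at most $4de$ by \eqref{eq: sub}. Put $\KK_3=\KK_2\cap\II_d$.

Altogether, $\mathcal Q=(S_d\otimes\OO)/\KK_3$ is torsion-free of rank $O(d)$, and $\deg\mathcal Q\le\sum'g_i+O(de)$. On the other hand, $\mathcal Q$ is an extension of $\VV_d$ by $\II_d/\KK_3$. From \eqref{eq: degree V} and \eqref{eq: quot} we obtain
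\begin{equation}\label{eq: lower}
d^2e\le 2\sum\nolimits'g_i+O(de).
\end{equation}

\smallskip\noindent\emph{Step 3: an upper bound for the genera.}
We regard the curves $Z_i\not\subseteq\Sing\Sigma_0$ as curves on $\Sigma$. Adjunction on $\Sigma_1$ gives $K_\Sigma=(e-2)\xi+(\delta-3)H-\Delta$, where $\Delta$ is supported over $\Sing\Sigma_1$. The divisor $\Delta$ is effective, because the conductor is effective and the resolution is minimal. Hence $2g_i-2\le Z_i^2+ec_i+Z_i\cdot H$, and by \eqref{eq: sums}
\begin{equation}\label{eq: genus}
2\sum\nolimits'g_i\le\sum\nolimits'Z_i^2+O(de).
\end{equation}

Put $\varphi_i=c_i/\delta$ and $y_i=Z_i\cdot H/e$, so that $\sum\varphi_i\le d$ and $\sum y_i\le d$. The class $Z_i-\varphi_iH$ is orthogonal to $\xi$, and $\xi^2=0$. By the Hodge index theorem its square is nonpositive, that is,
\[
Z_i^2\le e\,\varphi_i(2y_i-\varphi_i).
\]
For $0\le\varphi\le d$ and $y\ge 0$, define $q_\varphi(y)=\max_{0\le t\le\varphi}t(2y-t)$. This function of $y$ is convex, nondecreasing and zero at the origin, hence superadditive. Moreover $q_\varphi(d)=d^2-(d-\varphi)^2$. Take $\varphi=\varphi_1=c/\delta$. Since $\varphi_i\le d-\varphi$ for $i\ge 2$, we get
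\[
\frac1e\sum\nolimits'Z_i^2\le q_\varphi(y_1)+q_{d-\varphi}(d-y_1)\le\max\{q_\varphi(d),q_{d-\varphi}(d)\}=d^2-\min\{\varphi,d-\varphi\}^2.
\]
The second inequality holds by convexity in $y_1\in[0,d]$. Together with \eqref{eq: lower} and \eqref{eq: genus}, this proves the proposition.
\end{proof}

\subsection{Proof of Theorem \ref{thm: cone}}\label{proof3}
We fix $n_0\ge 7$ so that $d>256\max\{1,\theta\}$ for all $d\ge 2n_0$.

\begin{proof}[Proof of Theorem \ref{thm: cone}]
Let $Z_1\subseteq\P^1\times X$ be the image of $\widetilde C$. We first show that
\begin{equation}\label{eq: claim}
\text{the general $\Gamma_u$ is collinear, and every curve on $X$ has gonality greater than $d-c$.}
\end{equation}

Suppose that $d\ge 4n$, and put $a=d-2n-1$. By Proposition \ref{prop: positive}(1) and Lemma \ref{lem: trace}, the set $\Gamma_u$ satisfies $\mathrm{CB}(a)$, and every curve on $X$ has gonality at least $a+2$. Since $c\le d-1\le 2a+1$, Theorem \ref{thm: CB}(1) shows that $\Gamma_u$ is collinear. Also $d-c\le 2n-1<a+2$. This proves \eqref{eq: claim}.

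Suppose now that $2n\le d<4n$ and $n\ge n_0$. Put $a=d-n-\lfloor n/2\rfloor-2\ge d/4-2$. By Proposition \ref{prop: positive}(2) and Lemma \ref{lem: trace}, the set $\Gamma_u$ satisfies $\mathrm{CB}(a)$, and every curve on $X$ has gonality at least $d/4>64$. In particular $c>64$, and $X$ contains no curve of degree at most $4$. As $5a-11\ge d>c$, Theorem \ref{thm: CB}(2) places $\Gamma_u$ on a reduced curve $D'$ of degree at most $4$.

Consider the irreducible curves of degree at most $4$ that contain more than $16$ points of $\Gamma_u$. There is at least one, since $c>64$. Each is a component of $D'$, by B\'ezout's theorem. As $u$ varies, these curves sweep out finitely many surfaces in $\P^1\times\P^{n+1}$. Choose one of them, $\Sigma_0$, that dominates $\P^1$. Its general fiber has degree $\delta\le 4$. It meets $Z_1$ in infinitely many points, so it contains $Z_1$.

Since $X$ contains no curve of degree at most $4$, the surface $\Sigma_0$ is not contained in $\P^1\times X$, and its image in $\P^{n+1}$ is a surface. A reduced curve of degree at most $4$ has at most $6$ singular points, so $Z_1\not\subseteq\Sing\Sigma_0$. Proposition \ref{prop: splitting} gives
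\[
\min\{c/\delta,\ d-c/\delta\}\le\sqrt{\theta d}<d/16.
\]
But $c/\delta\ge d/16$, so $d-c/\delta<d/16$. As $c<d$, this forces $\delta=1$ and $d-c<d/16$. Thus \eqref{eq: claim} holds in this case as well.

Let $\ell_u$ be the line spanned by $\Gamma_u$. On the ruled surface over $\P^1$ formed by these lines, $X$ cuts out $Z_1$ plus a residual divisor of degree $d-c$ over $\P^1$. A component of the residual divisor that dominates $\P^1$ has gonality at most $d-c$. By \eqref{eq: claim}, its image in $X$ is a point, and this point lies on every $\ell_u$. The lines $\ell_u$ are not all equal, because $C$ is not a line. Hence there is only one such point $x$, and $\ell_u\cdot X=\Gamma_u+(d-c)x$ for general $u$.
\end{proof}

\section{Planes with higher-order contact}\label{sec: planes}

We now construct the extremal curves. For $k=n$ they were obtained by a different argument in \cite{BCFS}.

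\begin{proposition}\label{prop: existence}
Let $X\subseteq\P^{n+1}$ be a hypersurface of degree $d\ge 2n\ge 4$ containing no line. Let $1\le k\le n$ and $h=h(n,k)$. Then $X$ has a $k$-dimensional subvariety covered by components of plane sections with a point of multiplicity at least $h$. In particular, $\gon_k(X)\le d-h$.
\end{proposition}
\begin{proof}
Put $r=\binom{h+1}{2}\le 3n-k$. Then $h\le n+1$, since $\binom{n+3}{2}>3n$. We also have $r\ge n+1$. This is clear if $h\ge n$, and otherwise the maximality of $h$ gives $r\ge 3n-k-h\ge n+1$.

Let $\mathbb F$ be the variety of pairs $(x,\Pi)$ of a point and a plane through it. Let $R$ be its tautological bundle of rank three, and let $\eta$ be the hyperplane class of $x$. The bundle of jets of order $h-1$ of $\OO(d)$ along the planes is
\[
\JJ=\Sym^{h-1}R^\vee\otimes\OO((d-h+1)\eta),
\]
of rank $r$. The equation $F$ of $X$ defines the section $(x,\Pi)\mapsto(\partial_x^{\,d-h+1}F)|_\Pi$. It vanishes exactly when $F|_\Pi$ has multiplicity at least $h$ at $x$.

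Fix a linear space $L\subseteq\P^{n+1}$ of codimension $k+1$, and let $\Omega\subseteq\mathbb F$ be the locus where $\Pi$ meets $L$. We claim that the class
\[
c_r(\JJ)\cap[\Omega]=\sum_{i=0}^r(d-h+1)^i\,\eta^i\,c_{r-i}(\Sym^{h-1}R^\vee)\cap[\Omega]
\]
is nonzero. The bundle $R^\vee$ is globally generated and $\mathbb F$ is homogeneous, so every summand is effective \cite[Chapter 12]{Ful}. It suffices to show that the summand with $i=n+1$ is nonzero.

That summand is computed on the fiber over a general point $x$, which is the Grassmannian of lines in $\P^n$. There $R^\vee=\OO\oplus U^\vee$, and $\Omega$ restricts to a subvariety of dimension $2n-1-k\ge r-n-1$. Let $\alpha,\beta$ be the Chern roots of $U^\vee$, so that $\sigma=\alpha+\beta$ is ample and $\tau=\alpha\beta$ is effective. We have
\[
c(\Sym^{h-1}R^\vee)=\prod_{a,b\ge 0,\ a+b\le h-1}(1+a\alpha+b\beta).
\]
For $a\ne b$, the factors indexed by $(a,b)$ and $(b,a)$ multiply to $1+(a+b)\sigma+ab\sigma^2+(a-b)^2\tau$. So the product is a polynomial in $\sigma$ and $\tau$ with nonnegative coefficients. Setting $\beta=0$ shows that the coefficient of $\sigma^i$ is positive for $0\le i\le r-h$. Since $0\le r-n-1\le r-h$, the class $c_{r-n-1}$ is a positive multiple of $\sigma^{r-n-1}$ plus an effective class. This proves the claim.

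Hence the section of $\JJ$ vanishes somewhere on $\Omega$. The union of the planes in its zero locus is closed and meets every $L$, so it has dimension at least $k+1$. Choose an irreducible $(k-1)$-dimensional subvariety of the zero locus whose planes fill a variety $Y$ of dimension $k+1$. Their sections by $X$ form a family of curves with total space of pure dimension $k$, which maps onto $Y\cap X$. Some component of the total space has a $k$-dimensional image, and this is the required subvariety.

Finally, a general line through $x$ in $\Pi$ meets $X$ in at most $d-h$ further points. No component of $X\cap\Pi$ is a line, so projection from $x$ shows that each component has gonality at most $d-h$.
\end{proof}

\section{Cones of higher-order tangent lines}\label{sec: cones}

Throughout this section, $X$ is as in Theorem \ref{thm: main}. For $x\in X$ and $2\le h\le d$, let $\Lambda_x^h\subseteq\P^n$ be the set of lines $\ell\ni x$ with $\ell\cdot X\ge hx$. If $x=[1:0:\cdots:0]$ and $F=\sum_{i\ge 1}x_0^{d-i}f_i(x_1,\dots,x_{n+1})$, then
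\[
\Lambda_x^h=V(f_1,\dots,f_{h-1}).
\]
Let $Q_1^h$ be the set of pairs $(x,\ell)$ such that $[\ell]$ lies on a line contained in $\Lambda_x^h$. Let $Q_2^h$ be the set of pairs such that $[\ell]$ lies on a rational curve in $\Lambda^h_x$ that is not a line. We say that a set \emph{has dimension at most $b$} if it lies in a countable union of varieties of dimension at most $b$. For $b<0$ this means that the set is empty.

\begin{lemma}\label{lem: count}
The set $Q_1^h$ has dimension at most $3n-\binom{h+1}{2}$. If $h\ge 4$ and $\binom h2\ge n+1$, then $Q_2^h$ has dimension at most $4n+2-h^2$.
\end{lemma}
\begin{proof}
The triples $(x,\ell,F)$ with $\ell\cdot V(F)\ge hx$ form a homogeneous vector bundle over the flag variety, of total dimension $\dim S_d+2n+1-h$. On the fiber over a fixed flag, $F\mapsto(f_1,\dots,f_{h-1})$ is a linear surjection onto the space $A$ of Section \ref{sec: swept}, with $m=n$, $p=[\ell]$ and degrees $(1,\dots,h-1)$. Here $\kappa(n)=\binom h2-n-1$.

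Vanishing on a given line through $p$ imposes $\binom h2$ conditions on $A$, and there are $n-1$ parameters of such lines. So the triples defining $Q_1^h$ have codimension at least $\binom h2-n+1$. By Proposition \ref{prop: rational}, those defining $Q_2^h$ have codimension at least $h(h-1)-2n-1$. Subtracting these numbers from $2n+1-h$ bounds the fibers over a very general $F$, and gives the stated values.
\end{proof}

Let $C\subseteq X$ be a curve of gonality $c\le d-h$. By Theorem \ref{thm: cone}, the lines $\ell_u$ trace out a rational curve $R_C\subseteq\Lambda_x^h$, and $C$ lies on the cone over $R_C$. A line meets $X$ in finitely many points. Therefore:
\begin{equation}\label{eq: sweep}
\begin{gathered}
\text{if $Q_1^h$ has dimension at most $b$, so does the union of the curves $C$ with $R_C$ a line;}\\
\text{if $Q_2^h$ has dimension at most $b$, so does the union of the remaining curves $C$.}
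\end{gathered}
\end{equation}

\subsection{Proof of Theorem \ref{thm: main}}\label{proof1}

\begin{proof}[Proof of Theorem \ref{thm: main}]
The upper bound is Proposition \ref{prop: existence}. For the lower bound, put $h=h(n,k)+1$, so that $\binom{h+1}{2}\ge 3n-k+1\ge 2n+1$. By Lemma \ref{lem: count}, the set $Q_1^h$ has dimension at most $k-1$.

If $n=2$, then $\Lambda_x^h$ lies in the line $V(f_1)$, because $X$ is smooth. So $Q_2^h$ is empty.

If $n\ge 3$, then $h\ge 4$, and we claim that $\kappa=\binom h2-n-1$ is at least $1$. For $h<n$ this follows from $\kappa\ge n-h$. For $h\ge n$ it follows from $\kappa\ge\binom h2-h-1$. By Lemma \ref{lem: count}, the set $Q_2^h$ has dimension at most
\[
4n+2-h^2=3n-\binom{h+1}{2}-(\kappa-1)\le k-1.
\]

By \eqref{eq: sweep}, the curves of gonality at most $d-h$ lie in a countable union of subvarieties of dimension less than $k$. They cannot cover a dense open subset of a $k$-dimensional variety. Hence $\gon_k(X)\ge d-h(n,k)$.
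\end{proof}

\subsection{Proof of Theorem \ref{thm: plane}}\label{proof2}

\begin{proof}[Proof of Theorem \ref{thm: plane}]
We may assume that $h<d$, since otherwise both classes of curves are empty. From $h^2\ge 4n+2$ we get $h\ge 4$ and $\binom h2\ge 3h^2/8\ge n+1$. By Lemma \ref{lem: count}, the set $Q_2^h$ is at most countable. A single rational curve in some $\Lambda_x^h$ that is not a line would make it uncountable, so it is empty.

Let $C$ be a curve of gonality $c\le d-h$. Then $R_C$ is a line, and the cone over it is a plane $\Pi$. A general line through $x$ in $\Pi$ meets $X$ in $(d-c)x$ and in $c$ distinct points of $C$. Since $X$ contains no line, it follows that $X\cap\Pi=C$, with multiplicity $d-c\ge h$ at $x$.

Conversely, each component of a plane section with a point of multiplicity at least $h$ has gonality at most $d-h$. By what we just proved, such a component is the whole section.

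The union of these plane sections is the image of a projective incidence variety, so it is closed. Put $k=3n-\binom{h+1}{2}$, and note that $k<n$. By Lemma \ref{lem: count} and \eqref{eq: sweep}, the union has dimension at most $k$. In particular it is empty if $k\le 0$. If $k\ge 1$, then $h=h(n,k)$, and the dimension is at least $k$ by Proposition \ref{prop: existence}.

Finally, let $n\ge 13$ and $h=h(n,1)$. Then $h\ge 8$ and $3n\le\binom{h+2}{2}$. Hence $4n+2\le\frac23(h+1)(h+2)+2\le h^2$, and the classification applies to the curves of least gonality.
\end{proof}

\begin{remark}
The same count applies to covering families. Let $h=h(n,n)$ and $n\ge 28$. Then $h\ge 10$ and $n\le h(h+3)/4$, which gives $h^2\ge 3n+3$. By Lemma \ref{lem: count}, the set $Q_2^h$ has dimension at most $n-1$. So every curve of gonality $\gon_n(X)$ through a very general point of $X$ is a plane section. In the range \eqref{eq: range}, this answers a question raised in the introduction of \cite{BCFS}.
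\end{remark}

\end{document}
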